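\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks,citecolor=red]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\bA}{\mathbf A}
\newcommand{\bM}{\mathbf M}
\newcommand{\sR}{\mathsf R}
\newcommand{\sD}{\mathsf D}
\newcommand{\sw}{\mathsf w}
\newcommand{\sg}{\mathsf g}
\newcommand{\sj}{\mathsf j}
\newcommand{\sh}{\mathsf h}
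\newcommand{\fm}{\mathfrak m}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|||#1|||}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Square functions and non-tangential limits]{Square functions and non-tangential limits\\ for divergence form parabolic systems\\ with complex coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a complex, bounded, measurable and uniformly elliptic matrix on the half-space $\R^{n+2}_+$ which does not depend on the variable transversal to the boundary. It may depend on time. We prove that the square function and the non-tangential maximal function of an arbitrary weak solution to the system $\partial_tu-\dv(A\nabla u)=0$ have comparable $L^p$ norms, modulo constants, for every $0<p<\infty$. We also prove the local theorem of Calder\'on and Stein: at almost every boundary point, non-tangential boundedness, non-tangential convergence and finiteness of the square function are equivalent. In particular, bounded solutions satisfy Carleson measure estimates and have boundary values almost everywhere. We assume no De Giorgi-Moser-Nash estimates, no symmetry, no smallness, and no solvability of any boundary value problem. The results cover elliptic systems, and they also hold under a Carleson condition of arbitrary size on the oscillation of $A$. The proof does not use the solution of the Kato problem.
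\end{abstract}

\maketitle

\section{Introduction and statement of main results}

This paper concerns the boundary behavior of weak solutions to second order parabolic systems
\begin{equation}\label{eq}
\mathcal Hu:=\partial_tu-\dv(A\nabla u)=0
\end{equation}
in $\R^{n+2}_+=\{(x,t,\lambda)\in\R^n\times\R\times\R:\ \lambda>0\}$, $n\ge1$. The function $u$ takes values in $\C^m$, $m\geq 1$, and $\nabla=(\nabla_{||},\partial_\lambda)$ is the gradient in $(x,\lambda)$. The complex matrix $A$ is measurable, and for some $\Lambda\geq 1$ it satisfies
\begin{equation}\label{ell}
\Lambda^{-1}|\xi|^2\le\operatorname{Re}(A\xi\cdot\bar\xi),\qquad |A\xi|\le\Lambda|\xi|,\qquad \xi\in\C^{m(n+1)},
\end{equation}
almost everywhere. Our main structural assumption is
\begin{equation}\label{ind}
A(x,t,\lambda)=A(x,t).
\end{equation}

The size of a solution near the boundary can be measured by its non-tangential maximal function or by its square function. The first gives the classical formulation of the Dirichlet problem. The second is the quantity with which the theory for complex coefficients works. In \cite{N2}, following \cite{AAAHK}, a square function bound is part of the definition of the $L^2$ Dirichlet problem, and in \cite{AEN1} it is the hypothesis under which solutions are represented by layer potentials. One would like to know that the two ways of measuring a solution agree, whether or not the Dirichlet problem is solvable.

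The difficult direction is to control the square function by the maximal function. For real scalar equations satisfying \eqref{ind} this was achieved in \cite{HKMP} in the elliptic case and in \cite{AEN2} in the parabolic case, and it is the main step towards the $A_\infty$ property of elliptic and parabolic measure. Those proofs depend on the equation being real and scalar. To our knowledge the estimate has remained open for a general complex matrix, already for one elliptic equation, and it was not known whether bounded solutions have boundary values almost everywhere. We settle these questions for all systems satisfying \eqref{ell} and \eqref{ind}.

\subsection{Statement of main results}
We write $z=(x,t)$, we let $\|z\|=\max\{|x_1|,\dots,|x_n|,|t|^{1/2}\}$, and we let $Q_r(z)=\{y:\|y-z\|<r\}$. Solutions to \eqref{eq} need not be locally bounded, so we use averages over Whitney regions. For $a\ge2$ let
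\[
W_a(z,\lambda)=Q_{a\lambda}(z)\times(\lambda/a,a\lambda),\qquad
\av f_a(z,\lambda)=\Bigl(\fint_{W_a(z,\lambda)}|f|^2\Bigr)^{1/2}.
\]
The non-tangential maximal function and the square function are
\[
\tilde N_*u(z)=\sup_{\lambda>0}\av u_2(z,\lambda),\qquad
Su(z)=\Bigl(\int_0^\infty\int_{Q_\lambda(z)}|\nabla u(y,\lambda)|^2\,\frac{dy\,d\lambda}{\lambda^{n+1}}\Bigr)^{1/2}.
\]
We write $\tilde N_*^Ru$ and $S^Ru$ when $\lambda$ is restricted to $(0,R)$. We say that $u$ has the \emph{non-tangential limit} $\ell\in\C^m$ at $z$ if $\av{u-\ell}_2(z,\lambda)\to0$ as $\lambda\to0$. We call $\beta\ge0$ a \emph{Carleson function}, with constant $\Gamma$, if
\[
\int_0^R\int_{Q_R(z)}\beta^2\,\frac{dy\,d\lambda}\lambda\le\Gamma R^{n+2}\quad\text{for all }z\in\R^{n+1},\ R>0.
\]
Our method applies to a second class of coefficients as well, namely those for which
\begin{equation}\label{dkp}
(z,\lambda)\mapsto\osc_{W_8(z,\lambda)}A\quad\text{is a Carleson function,}
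\end{equation}
where $\osc$ is the essential oscillation. In the following statements $c$ depends only on $n$, $m$, $\Lambda$, on $p$ when it appears, and on the Carleson constant if \eqref{dkp} is assumed.

\begin{theorem}\label{thA}
Assume that $A$ satisfies \eqref{ell} and either \eqref{ind} or \eqref{dkp}. Let $0<p<\infty$ and let $u$ be a weak solution to \eqref{eq} in $\R^{n+2}_+$. Then
\[
\|Su\|_p\le c\,\|\tilde N_*u\|_p .
\]
Conversely, if $Su\in L^p(\R^{n+1})$, then there is a constant $u_\infty\in\C^m$ such that
\[
\|\tilde N_*(u-u_\infty)\|_p\le c\,\|Su\|_p .
\]
\end{theorem}

\begin{theorem}\label{thB}
Let $A$ and $u$ be as in Theorem \ref{thA}. For almost every $z\in\R^{n+1}$ the following statements are equivalent.
\begin{enumerate}
\item[$(i)$] $\tilde N_*^1u(z)<\infty$.
\item[$(ii)$] $S^1u(z)<\infty$.
\item[$(iii)$] $u$ has a non-tangential limit at $z$.
\end{enumerate}
\end{theorem}

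\begin{corollary}\label{corC}
Let $A$ and $u$ be as in Theorem \ref{thA}, and assume that $\tilde N_*u\le1$. Then $u$ has a non-tangential limit almost everywhere, and for all $z$ and $R$,
\[
\int_0^R\int_{Q_R(z)}|\nabla u|^2\,\lambda\,dy\,d\lambda\le cR^{n+2}.
\]
\end{corollary}

\begin{corollary}\label{corD}
Let $A$ and $u$ be as in Theorem \ref{thA}, and assume that $\tilde N_*u\in L^2(\R^{n+1})$. Then $u(\cdot,\lambda)$ converges as $\lambda\to0$, non-tangentially almost everywhere and in $L^2(\R^{n+1})$, and
\[
\sup_{\lambda>0}\|u(\cdot,\lambda)\|_2+\Bigl(\int_{\R^{n+2}_+}|\nabla u|^2\,\lambda\,dz\,d\lambda\Bigr)^{1/2}\le c\,\|\tilde N_*u\|_2 .
\]
\end{corollary}

\begin{remark}
The left hand side in Corollary \ref{corD} is the quantity whose finiteness defines the class of solutions to the Dirichlet problem in \cite{N2}. Hence every solution in the classical class $\tilde N_*u\in L^2$ belongs to that class, with no assumption on solvability or on the invertibility of layer potentials.
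\end{remark}

\begin{remark}\label{remell}
All four statements hold for elliptic systems $\dv(A\nabla u)=0$ in $\R^{n+1}_+$, with norms taken on $\R^n$, see Remark \ref{remell2}. Condition \eqref{ind} is preserved when a time-independent Lipschitz graph is flattened, so the results also apply above such graphs. We use the pointwise condition \eqref{ell} in an essential way, and we do not treat systems which only satisfy a G\aa rding inequality.
\end{remark}

\begin{remark}
For a real scalar equation, Corollary \ref{corC} is the estimate from which the $A_\infty$ property is derived in \cite{AEN2}. That result is not new, but Sections \ref{sec3}--\ref{sec5} give a proof of the estimate which is independent of the Kato square root estimate.
\end{remark}

\subsection{Relation to the literature}
For harmonic functions, Theorem \ref{thB} is due to Calder\'on \cite{C} and Stein \cite{St}, and Theorem \ref{thA} to Burkholder and Gundy \cite{BG} and Fefferman and Stein \cite{FS}. For real equations the equivalence holds with respect to any measure which is $A_\infty$ with respect to elliptic measure, see \cite{DJK}. In the opposite direction, Kenig, Koch, Pipher and Toro \cite{KKPT} showed that the equivalence, localized to Lipschitz subdomains, implies $A_\infty$, and they proved it in the plane for real matrices independent of $\lambda$. All dimensions were reached in \cite{HKMP}, and parabolic equations in \cite{AEN2}. These two papers rest on the solution of the Kato problem, \cite{AHLMT} and \cite{N1}, \cite{AEN1}, and they are the closest predecessors of the present one. Symmetric systems with constant coefficients in Lipschitz domains were treated in \cite{DKPV}.

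For complex coefficients and systems satisfying \eqref{ind}, the first order approach gives bounds for the maximal function in terms of the square function. See \cite{AA} and \cite{AS} in the elliptic case, and \cite{AEN1} in the parabolic case with $p=2$. It does not give the reverse bound for an individual solution. Accordingly, uniqueness in the maximal function class is proved in \cite{AEN1} and \cite{AE} by separate arguments, which presuppose solvability of a boundary value problem. Condition \eqref{dkp} goes back to \cite{HL} and \cite{KP}. Under conditions of this type, square function estimates were obtained for $p$-elliptic complex equations in \cite{DP} and for elliptic systems in \cite{DHM}, in both cases under additional structural assumptions.

In the generality considered here, solvability itself cannot be expected. The $L^2$ Dirichlet problem can fail for real non-symmetric matrices \cite{KKPT}, and for real symmetric matrices depending on time \cite{N3}. In particular, $\tilde N_*u$ cannot be replaced by the boundary values of $u$ in Theorem \ref{thA}. The Neumann problem can fail for every $p$, under either of our two structural assumptions \cite{Mo}. For real scalar equations satisfying \eqref{ind}, the Regularity problem is solvable for $p$ close to $1$ \cite{DPU}.

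\subsection{Proofs and organization of the paper}
Testing \eqref{eq} with $\lambda u$ gives the square function together with the term $\int(A\nabla u)_\perp\cdot u$, where $\perp$ denotes the transversal component. For a real scalar equation the leading part of this term contains the exact derivative $\partial_\lambda(u^2)$. For a complex equation or a system it does not. We get around this in two steps.

In the first step we show that, on solutions and when tested against smooth functions, $A$ acts like a smooth matrix $\bar A$, up to an error which is a Carleson function. This notion is defined in Section \ref{sec2}, and $\bar A$ is constructed in Section \ref{sec3}. The tools come from homogenization. We use the convex variational formulation of non-symmetric and parabolic equations \cite{BE}, \cite{FP}, the subadditive energies of \cite{DM}, the multiscale Poincar\'e inequality, and oscillating test functions \cite{MT}. Our treatment of them is modelled on \cite{AKM} and \cite{ABM}. Here there is no periodicity and no randomness. The point is that the subadditivity defects telescope, and that under \eqref{ind} this alone gives a Carleson estimate.

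In the second step we cut $u$ off to a sawtooth region, which produces a function $w$ vanishing near the boundary, and we take the Fourier transform in $z$. For a frequency of parabolic size $\rho$ we distinguish three ranges of $\lambda\rho$. The contribution of $\lambda\rho\gg1$ is small by the Poincar\'e inequality, and that of $\lambda\rho\ll1$ is small by the equation. In the remaining range $A$ can be replaced by $\bar A$, and an energy inequality bounds $\nabla w$ by the values of $w$ where $\lambda\rho$ is small. These values are in turn small because $\nabla u$ has a cancellation property. The cancellation is proved in Section \ref{sec4}, by integrations by parts in the style of \cite{HL} and \cite{KP}. The argument just described occupies Section \ref{sec5}. In Section \ref{sec6} the same cancellation is used to estimate the maximal function, and in Section \ref{sec7} we prove the main results by the good-$\lambda$ method of \cite{BG}.

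\section{Preliminaries}\label{sec2}

\subsection{Notation}
We identify $\C^m$ with $\R^{2m}$. This turns \eqref{eq} into a real system which satisfies \eqref{ell}. From now on all functions are real, with the exception of Fourier transforms. We let $\partial_{n+1}=\partial_\lambda$, and we split fluxes as $J=(J_{||},J_\perp)$. We write $X\lesssim Y$ if $X\le cY$ with $c$ depending only on $n$, $m$, $\Lambda$, the constant $\Gamma$ of Definition \ref{defeff} once it has been fixed, and fixed apertures and exponents. Dependence on other parameters is shown by a subscript.

Let $r\circ z=(rx,r^2t)$. Given a kernel $k$ on $\R^{n+1}$ we let
\[
k_\lambda*f(z)=\int k(y)f(z-\lambda\circ y)\,dy .
\]
If $f$ is defined on $\R^{n+2}_+$, the convolution acts on $f(\cdot,\lambda)$. We let
\[
d\mu=\frac{dz\,d\lambda}\lambda,\qquad \tn f=\Bigl(\int_{\R^{n+2}_+}|f|^2\,d\mu\Bigr)^{1/2}.
\]
By Fubini's theorem,
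\begin{equation}\label{fub}
\tn{\av f_a}=\tn f,\qquad \int|fg|\,d\mu\le\int\av f_2\av g_2\,d\mu .
\end{equation}
We fix a smooth non-decreasing function $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

\subsection{Weak solutions and energy estimates}
A weak solution is a function $u$ such that $u,\nabla u\in L^2_{\rm loc}$ and \eqref{eq} holds in the sense of distributions. Weak solutions satisfy the Caccioppoli and Poincar\'e inequalities
\begin{equation}\label{cacc}
\lambda\av{\nabla u}_a\lesssim\av u_{2a},\qquad \inf_{\ell}\av{u-\ell}_a\lesssim\lambda\av{\nabla u}_{2a}.
\end{equation}
If \eqref{ind} holds, then difference quotients show that each $\partial_\lambda^ku$ is a weak solution and that
\begin{equation}\label{cacck}
\lambda^k\av{\nabla\partial_\lambda^ku}_a\le c_k\av{\nabla u}_{2a}.
\end{equation}
Given a solution $u$ we always write
\[
\sigma(z,\lambda)=\lambda\av{\nabla u}_{100}(z,\lambda).
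\]

\subsection{Change of aperture}
Let
\[
N_a(z)=\sup_{\lambda>0}\av u_a(z,\lambda),\qquad
S_a(z)=\Bigl(\int_0^\infty\bigl(\lambda\av{\nabla u}_a(z,\lambda)\bigr)^2\,\frac{d\lambda}\lambda\Bigr)^{1/2}.
\]
For $a\ge2$ and $0<p<\infty$ we have $\|N_a\|_p\approx\|\tilde N_*u\|_p$ and $\|S_a\|_p\approx\|Su\|_p$, and the aperture of the cone in $Su$ does not affect its $L^p$ norm up to constants. These are standard facts about arbitrary functions, see \cite{FS} and \cite{CMS}. Note also that $\lambda\av{\nabla u}_a(z,\lambda)\lesssim S_{2a}(z)$.

\subsection{Effective matrices}
For $f\in L^2_{\rm loc}(\R^{n+2}_+)$ let
\[
f^\sharp(z,\lambda)=\sup\Bigl\{\Bigl|\int f(z+\lambda\circ y,\lambda)\varphi(y)\,dy\Bigr|:\ \varphi\in C_0^2(Q_1(0)),\ \|\varphi\|_{C^2}\le1\Bigr\}.
\]

\begin{definition}\label{defeff}
We say that $A$ \emph{admits an effective matrix}, with constant $\Gamma$, if there is a smooth matrix function $\bar A$ on $\R^{n+2}_+$, satisfying \eqref{ell} with $\Gamma$ in place of $\Lambda$, and a function $0\le\beta\le\Gamma$, such that the following hold.
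\begin{enumerate}
\item[$(i)$] $\beta$ is a Carleson function with constant $\Gamma$.
\item[$(ii)$] $\lambda^{|\alpha|+2j}|\nabla^\alpha\partial_t^j\bar A|\le\beta(z,\lambda)$ on $W_2(z,\lambda)$, for $1\le|\alpha|+j\le2$.
\item[$(iii)$] $\av{((A-\bar A)\nabla u)^\sharp}_2\le\beta\av{\nabla u}_{100}$ for every weak solution $u$ to \eqref{eq} in $\R^{n+2}_+$.
\end{enumerate}
\end{definition}

By $(ii)$, the scaled derivatives of $\bar A$ at a point of $W_a(z,\lambda)$ are bounded by the values of $\beta$ on a subset of $W_{5a}(z,\lambda)$ of relative measure at least $a^{-c}$. Hence
\begin{equation}\label{oscbar}
\osc_{W_a(z,\lambda)}\bar A\lesssim a^c\av\beta_{5a}(z,\lambda),\qquad a\ge2,
\end{equation}
with constants independent of $a$.

\begin{theorem}\label{theff}
Assume that $A$ satisfies \eqref{ell} and either \eqref{ind} or \eqref{dkp}. Then $A$ admits an effective matrix, with a constant depending only on $n$, $m$, $\Lambda$ and, in the second case, the Carleson constant.
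\end{theorem}

Under \eqref{dkp} this is immediate. We take $\bar A(z,\lambda)=\int A(z+\lambda\circ y,\lambda r)\psi(y,r)\,dy\,dr$, where $0\le\psi\in C_0^\infty(Q_1(0)\times(1,2))$ has integral one, and $\beta=c\osc_{W_8}A$. The case \eqref{ind} is the subject of the next section. After that section, the only property of $A$ that we use, besides \eqref{ell}, is that it admits an effective matrix.

\section{Existence of effective matrices}\label{sec3}

In this section we assume \eqref{ell} and \eqref{ind}, and we regard $A$ as defined on all of $\R^{n+2}$. A \emph{cube} of size $r$ is a set $\cQ=Q_r(z)\times I$, where $I$ is an interval of length $2r$. Statements about a single cube are formulated for $r=1$ and are extended by parabolic scaling.

\subsection{Weak norms}
In this section $\|\cdot\|$ denotes the norm of $L^2(\cQ)$ for the normalized measure. Let $\cD_j$ be the partition of $\cQ$ into congruent cubes of size $2^{-j}$, and let $\EE_j$ be the corresponding averaging operator. We let
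\[
[Y]^2=\sum_{j\ge0}2^{-j}\|\EE_jY\|^2\le2\|Y\|^2 .
\]
Expanding $G$ in martingale differences we see that
\begin{equation}\label{weakdual}
\Bigl|\fint_\cQ Y\cdot G\Bigr|\lesssim[Y]\Bigl(\|G\|+\sup_j2^j\|G-\EE_jG\|\Bigr).
\end{equation}
Let $N=2m(n+1)$. For $Y=(e,h)\in\R^N\times\R^N$ we let $\sR Y=(h,e)$. We define
\[
\cK=\{(\nabla v,h):\ v,\nabla v,h\in L^2(\cQ),\ \partial_tv=\dv h\text{ in }\cQ\},
\]
and we let $\cK_0$ be the closure in $L^2$ of the pairs in $\cK$ with $v,h\in C_0^\infty(\cQ)$. Constant pairs belong to $\cK$.

\begin{lemma}\label{lemK}
The following hold.
\begin{enumerate}
\item[$(i)$] The elements of $\cK_0$ have mean zero. A pair $Y\in L^2$ belongs to $\cK$ if and only if $\sR Y\perp\cK_0$. In particular $\cK_0\subset\cK$.
\item[$(ii)$] If $Y=(\nabla v,h)\in\cK$, then $\inf_\ell\|v-\ell\|\lesssim[Y]$.
\item[$(iii)$] If $Y,Y'\in\cK$ and $\varphi\in C_0^2(\cQ)$, then $\bigl|\fint_\cQ\varphi\,Y\cdot\sR Y'\bigr|\lesssim\|\varphi\|_{C^2}[Y]\,\|Y'\|$.
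\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=(x,\lambda)$. If $(\nabla\phi,g)\in\cK$ has compact support, then $\int\nabla\phi=0$ and $\int g_i=-\int X_i\partial_t\phi=0$. Integration by parts shows that $\sR\cK\perp\cK_0$. Conversely, suppose that $\sR(e,h)\perp\cK_0$. Testing with pairs $(0,g)$, $\dv g=0$, we find that $e=\nabla v$ for some $v\in L^2(\cQ)$. If $\phi\in C_0^\infty(\cQ)$ and $\int\phi\,dX=0$ for all $t$, then $\partial_t\phi=\dv g$ for some $g\in C_0^\infty(\cQ)$, and
\[
0=\int\nabla v\cdot g+h\cdot\nabla\phi=\int-v\cdot\partial_t\phi+h\cdot\nabla\phi .
\]
Thus $\partial_tv-\dv h$ is a distribution in $t$ alone. Testing with a fixed function of $X$ shows that it has a primitive in $L^2$. Subtracting this primitive from $v$ we obtain $(i)$.

To prove $(ii)$, let $v_{\cQ'}$ be the average of $v$ against a fixed smooth bump of integral one, rescaled to have compact support in $\cQ'$. Let $\cQ'\in\cD_k$ and let $\cQ''\in\cD_{k+1}$ be contained in $\cQ'$. The difference of the two bumps has integral zero, so it equals $\dv K+\partial_tK'$ with $K,K'\in C_0^\infty(\cQ')$. Hence
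\[
v_{\cQ''}-v_{\cQ'}=\int-\nabla v\cdot K+h\cdot\nabla K',
\]
and \eqref{weakdual} gives $|v_{\cQ''}-v_{\cQ'}|\lesssim2^{-k}[Y]_{\cQ'}$, where $[Y]_{\cQ'}$ is the weak norm relative to $\cQ'$. The mean of $[Y]_{\cQ'}^2$ over $\cQ'\in\cD_k$ is $\sum_j2^{-j}\|\EE_{j+k}Y\|^2\le2^k[Y]^2$. If $v^k$ equals $v_{\cQ'}$ on each $\cQ'\in\cD_k$, it follows that $\|v^{k+1}-v^k\|\lesssim2^{-k/2}[Y]$. Since $v^k\to v$ in $L^2$, this proves $(ii)$.

To prove $(iii)$, let $Y=(\nabla v,h)$ and $Y'=(\nabla v',h')$, with $v$ and $v'$ of mean zero, and let $\|\varphi\|_{C^2}=1$. By mollification,
\[
\int\varphi\,Y\cdot\sR Y'=\int(v\cdot v')\,\partial_t\varphi-\int h'\cdot(v\otimes\nabla\varphi)-\int h\cdot(v'\otimes\nabla\varphi).
\]
The first two terms are controlled by $(ii)$. For the third we use \eqref{weakdual} with $G=v'\otimes\nabla\varphi$. By $(ii)$, applied in each cube of $\cD_j$, we have $\|G\|+2^j\|G-\EE_jG\|\lesssim\|Y'\|$.
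\end{proof}

\subsection{Subadditive matrices}
Write $A=s+k$ with $s$ symmetric and $k$ skew. Define a symmetric matrix $\bA$ of size $2N$ by
\[
Y\cdot\bA Y=e\cdot se+(h-ke)\cdot s^{-1}(h-ke),\qquad Y=(e,h).
\]
The eigenvalues of $\bA$ are bounded from above and below in terms of $\Lambda$. If $e'=s^{-1}(h-ke)$, then $\sR\bA Y=(e',se+ke')$, and therefore
\begin{equation}\label{alg}
\sR\bA Y+Y=\bigl(e'+e,\,A(e'+e)\bigr),\qquad \sR\bA Y-Y=\bigl(e'-e,\,-A^T(e'-e)\bigr).
\end{equation}
For $P\in\R^{2N}$ let $Y_P$ be the minimizer of $\fint_\cQ Y\cdot\bA Y$ over $Y\in P+\cK_0$. It is linear in $P$, and the minimum equals $P\cdot\bM P$ for a symmetric matrix $\bM=\bM(\cQ)$. Since the elements of $\cK_0$ have mean zero, $\bM$ has the same upper and lower bounds as $\bA$. The Euler-Lagrange equation is $\bA Y_P\perp\cK_0$. It implies that
\begin{equation}\label{EL}
Y_P\in\cK,\qquad \sR\bA Y_P\in\cK,\qquad \fint_\cQ\bA Y_P=\bM P,\qquad \|Y_P\|\lesssim|P| .
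\end{equation}
With $|\bM|$ denoting the Hilbert-Schmidt norm, we define
\[
d_j(\cQ)=\frac1{\#\cD_j}\sum_{\cQ'\in\cD_j}|\bM(\cQ')|^2-|\bM(\cQ)|^2,\qquad b(\cQ)^2=\sum_{j\ge0}2^{-j}d_j(\cQ).
\]

\begin{lemma}\label{lemb}
We have $0\le d_j\lesssim1$, and $[Y_P-P]+[\bA Y_P-\bM P]\lesssim b(\cQ)|P|$.
\end{lemma}

\begin{proof}
Let $Y^j$ and $\bM_j$ be the functions which, on each $\cQ'\in\cD_j$, equal the minimizer for $\cQ'$ and the matrix $\bM(\cQ')$, respectively. Then $Y^j\in P+\cK_0$, so that
\[
\fint_\cQ(Y^j-Y_P)\cdot\bA(Y^j-Y_P)=P\cdot D_jP,\qquad D_j:=\fint_\cQ\bM_j-\bM .
\]
Hence $D_j\ge0$ and $\|Y^j-Y_P\|^2\lesssim|P|^2\tr D_j$. Since $\bM$ is uniformly positive,
\[
d_j=\|\bM_j-\bM\|^2+2\tr(\bM D_j)\gtrsim\|\bM_j-\bM\|^2+\tr D_j .
\]
Furthermore $\EE_jY^j=P$ and $\EE_j\bA Y^j=\bM_jP$. Consequently
\[
\|\EE_j(Y_P-P)\|^2+\|\EE_j(\bA Y_P-\bM P)\|^2\lesssim d_j|P|^2,
\]
and we sum in $j$.
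\end{proof}

\begin{lemma}\label{lemclos}
For each cube $\cQ$ there is a constant matrix $A_\cQ$, satisfying \eqref{ell} with a constant depending only on $\Lambda$, such that the following hold.
\begin{enumerate}
\item[$(i)$] If $u\in L^2(\cQ)$, $\nabla u\in L^2(\cQ)$, $\mathcal Hu=0$ in $\cQ$ and $\varphi\in C_0^2(\cQ)$, then
\[
\Bigl|\fint_\cQ\varphi\,(A-A_\cQ)\nabla u\Bigr|\lesssim b(\cQ)\|\varphi\|_{C^2}\|\nabla u\| .
\]
\item[$(ii)$] If $\cQ\subset\cQ^*$ and the ratio of the sizes is at most $25$, then $|A_\cQ-A_{\cQ^*}|\lesssim b(\cQ)+b(\cQ^*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $b=b(\cQ)$, and write $\bM$ in $N\times N$ blocks $\bM_{ij}$. Given $\xi\in\R^N$ let $P=(0,\bM_{22}^{-1}\xi)$, and define $B$ by $B^T=(I-\bM_{12})\bM_{22}^{-1}$. By \eqref{alg} and \eqref{EL},
\[
Z:=\sR\bA Y_P-Y_P=(\nabla v,-A^T\nabla v)\in\cK
\]
for some $v$, and $Z$ has the mean $\bar Z=(\xi,-B^T\xi)$. By Lemma \ref{lemb}, $[Z-\bar Z]\lesssim b|\xi|$.

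If $u$ is as in $(i)$, then $Y'=(\nabla u,A\nabla u)\in\cK$. We have $Z\cdot\sR Y'=0$ and $\bar Z\cdot\sR Y'=\xi\cdot(A-B)\nabla u$. Hence Lemma \ref{lemK} $(iii)$, applied to $Z-\bar Z$ and $Y'$, proves the estimate in $(i)$ with $B$ in place of $A_\cQ$.

Next, fix $0\le\varphi\in C_0^\infty(\cQ)$ with mean one, and apply Lemma \ref{lemK} $(iii)$ to $Z-\bar Z$ and $Z+\bar Z$. Using Jensen's inequality and \eqref{weakdual} we obtain
\[
\xi\cdot B\xi\ge\fint_\cQ\varphi\,\nabla v\cdot A\nabla v-cb|\xi|^2\ge\Lambda^{-1}\Bigl|\fint_\cQ\varphi\nabla v\Bigr|^2-cb|\xi|^2\ge(\Lambda^{-1}-c'b)|\xi|^2 .
\]
We let $A_\cQ=B$ if $c'b\le(2\Lambda)^{-1}$, and $A_\cQ=I$ otherwise. In the second case $(i)$ is trivial.

To prove $(ii)$ we use the first identity in \eqref{alg} in the cube $\cQ^*$. It gives, for each $\xi$, a solution $u$ to $\mathcal Hu=0$ in $\cQ^*$ with $\|\nabla u\|\lesssim|\xi|$ and $[\nabla u-\xi]\lesssim b(\cQ^*)|\xi|$, the norms being relative to $\cQ^*$. With $\varphi$ as above, \eqref{weakdual} shows that $|\fint_\cQ\varphi\nabla u-\xi|\lesssim b(\cQ^*)|\xi|$. By $(i)$, applied in both cubes,
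\[
\Bigl|(A_\cQ-A_{\cQ^*})\fint_\cQ\varphi\nabla u\Bigr|\lesssim(b(\cQ)+b(\cQ^*))|\xi| ,
\]
and $(ii)$ follows.
\end{proof}

\subsection{The Carleson estimate}
By \eqref{ind}, the quantities attached to $\cQ=Q_r(z)\times I$ do not depend on $I$. We denote them by $\bM(z,r)$, $d_j(z,r)$, $b(z,r)$ and $A_{z,r}$. After rescaling to a fixed cube, $P\cdot\bM(z,r)P$ is an infimum of continuous functions of $(z,r)$. Hence all these quantities are Borel measurable.

\begin{lemma}\label{lemcar}
The function $b$ is a bounded Carleson function, with constants depending only on $n$, $m$ and $\Lambda$.
\end{lemma}

\begin{proof}
Fix $Q_R(z_0)$ and let $\phi(z)=\min\{1,(2-\|z-z_0\|/R)_+\}$. Let
\[
\Theta(r)=\int\phi(z)|\bM(z,r)|^2\,dz,
\]
so that $0\le\Theta\lesssim R^{n+2}$. The first term in $d_j(z,r)$ is an average of values $|\bM(z+r\circ y,2^{-j}r)|^2$, with $\|y\|<1$ and $y$ independent of $z$. Moving the translation to $\phi$ we find, for $r\le R$, that
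\[
\int\phi(z)d_j(z,r)\,dz\le\Theta(2^{-j}r)-\Theta(r)+c\,rR^{n+1}.
\]
We integrate over $(\eta,R)$ with respect to $dr/r$. The terms involving $\Theta$ telescope, and the result is at most $c(j+1)R^{n+2}$, uniformly in $\eta>0$. Since $d_j\ge0$ and $\sum_j2^{-j}(j+1)<\infty$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{theff}}
Let $0\le\psi\in C_0^\infty(Q_1(0)\times(8,9))$ have integral one, and let
\[
\bar A(z,\lambda)=\int A_{z+\lambda\circ y,\lambda r}\,\psi(y,r)\,dy\,dr,\qquad
\beta(z,\lambda)=c\bigl(b(z,50\lambda)+\av b_{50}(z,\lambda)\bigr),
\]
with $c$ large. Then $\bar A$ is smooth and uniformly elliptic, and $\beta$ is a bounded Carleson function by Lemma \ref{lemcar} and Fubini's theorem.

On $W_4(z,\lambda)$ the function $\bar A$ involves only matrices $A_{y,r}$ with $\|y-z\|<8\lambda$ and $2\lambda<r<36\lambda$. For these, Lemma \ref{lemclos} $(ii)$ gives $|A_{y,r}-A_{z,50\lambda}|\lesssim b(y,r)+b(z,50\lambda)$. We subtract the constant $A_{z,50\lambda}$ and differentiate the kernel. This proves the bounds in Definition \ref{defeff} $(ii)$, and it proves them on all of $W_4(z,\lambda)$.

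It remains to verify Definition \ref{defeff} $(iii)$. Let $u$ be a solution, let $y\in Q_\lambda(z)$ and $8\lambda<r<9\lambda$, and scale so that $\lambda=1$. The cube $\cQ=Q_r(y)\times(1/4,1/4+2r)$ contains $Q_1(z)\times(1/2,2)$ and is contained in $W_{20}(z,1)$. For $\varphi\in C_0^2(Q_1(z))$ with $\|\varphi\|_{C^2}\le1$, consider
\[
f(s)=\int\varphi\,(A-A_{y,r})\nabla u(\cdot,s).
\]
There are fixed functions $\phi_0,\phi_4\in C_0^2((1/2,2))$ such that $f(1)=\int f\phi_0+\int f^{(4)}\phi_4$. Indeed, we can take for $\phi_4$ a cut-off of $|s-1|^3/12$. By \eqref{ind}, $f^{(4)}$ has the same form as $f$, with $u$ replaced by the solution $\partial_\lambda^4u$. Applying Lemma \ref{lemclos} $(i)$ to $u$ and to $\partial_\lambda^4u$, and using \eqref{cacck}, we conclude that
\[
((A-A_{y,r})\nabla u)^\sharp(z,\lambda)\lesssim b(y,r)\av{\nabla u}_{40}(z,\lambda).
\]
Now fix $(z,\lambda)$, use this estimate at a point $(z',\lambda')\in W_2(z,\lambda)$, and average in $(y,r)$. Since $\osc_{W_4(z,\lambda)}\bar A$ is controlled by $\beta(z,\lambda)$, the constant matrix $\bar A(z',\lambda')$ can then be replaced by the function $\bar A$. If the constant $c$ in the definition of $\beta$ is large, the result is
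\[
((A-\bar A)\nabla u)^\sharp(z',\lambda')\le\frac{\beta(z,\lambda)}{c_1}\Bigl(\av{\nabla u}_{100}(z,\lambda)+\fint_{Q_{\lambda'}(z')}|\nabla u(\cdot,\lambda')|\Bigr),
\]
with $c_1$ as large as we wish. Taking the $L^2$ average over $W_2(z,\lambda)$ completes the proof.\qed

\section{A cancellation estimate}\label{sec4}

From now on $A$ satisfies \eqref{ell} and admits an effective matrix, and $u$ is a weak solution in $\R^{n+2}_+$. For a test function $V$ we let
\[
\nu_V(z,\lambda)=\|V(z+\lambda\circ\cdot,\lambda)\|_{C^2(Q_1(0))},\qquad
\sD V=\lambda|\nabla V|+\lambda^2|\partial_tV|+\lambda^3|\partial_t\partial_\lambda V| .
\]
In the following lemma the size of $V$ enters only through its product with $\beta$.

\begin{lemma}\label{lemcan}
Let $V$ have compact support in $\R^{n+2}_+$, and assume that $\nu_V\in L^\infty$ and $\sD V\in L^2$. Then
\[
\Bigl|\int\lambda u\cdot\partial_tV\,dz\,d\lambda\Bigr|+\sum_{j=1}^{n+1}\Bigl|\int\partial_ju\cdot V\,dz\,d\lambda\Bigr|
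\lesssim\int\sigma\bigl(\beta\av{\nu_V}_2+\av{\sD V}_2\bigr)\,d\mu .
\]
\end{lemma}

\begin{proof}
We denote the right hand side by $\mathcal R$. In this proof, integrals are taken with respect to $dz\,d\lambda$ unless otherwise indicated. For $j\le n$, integration by parts in $\lambda$ and in $x_j$ gives
\begin{equation}\label{can1}
\int\partial_ju\cdot V=\int\lambda\,(\partial_\lambda u\cdot\partial_jV-\partial_ju\cdot\partial_\lambda V).
\end{equation}
By \eqref{fub} this is bounded by $c\mathcal R$. Similarly,
\begin{equation}\label{can2}
\int\lambda u\cdot\partial_tV=-\frac12\int\lambda^2\partial_\lambda u\cdot\partial_tV-\frac12\int u\cdot\partial_t(\lambda^2\partial_\lambda V).
\end{equation}
The first term is bounded by $c\mathcal R$. In the second we decompose $\lambda^2\partial_\lambda V$ by a smooth continuous partition of unity subordinate to the regions $W_2(z,\lambda)$. In each piece we can subtract a constant from $u$, and the Poincar\'e inequality in \eqref{cacc} then gives the bound $c\mathcal R$. Testing the equation with $\lambda V$ we obtain
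\begin{equation}\label{can3}
\int(A\nabla u)_\perp\cdot V=-\int\lambda A\nabla u\cdot\nabla V+\int\lambda u\cdot\partial_tV,
\end{equation}
so that this integral is bounded by $c\mathcal R$ as well.

Let $\mathcal E=(A-\bar A)\nabla u$. The block $\bar A_{\perp\perp}$ is uniformly invertible. Hence
\[
\partial_\lambda u=B_0(A\nabla u)_\perp-\sum_{j=1}^nB_j\partial_ju-B_0\mathcal E_\perp,\qquad B_0=\bar A_{\perp\perp}^{-1},\quad B_j=\bar A_{\perp\perp}^{-1}\bar A_{\perp j}.
\]
By Definition \ref{defeff} $(ii)$, the functions $V_j=B_j^TV$ satisfy $\nu_{V_j}\lesssim\nu_V$ and $\av{\sD V_j}_2\lesssim\beta\av{\nu_V}_2+\av{\sD V}_2$. The contributions to $\int\partial_\lambda u\cdot V$ from the first two terms are therefore controlled by \eqref{can3} and \eqref{can1}, applied to $V_0$ and $V_j$. For the last term, a partition of unity in each slice, \eqref{fub} and Definition \ref{defeff} $(iii)$ give
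\[
\Bigl|\int\mathcal E_\perp\cdot V_0\Bigr|\lesssim\int\lambda\mathcal E^\sharp\,\nu_V\,d\mu\lesssim\int\sigma\beta\av{\nu_V}_2\,d\mu .\qedhere
\]
\end{proof}

\section{Square function estimates on sawtooth regions}\label{sec5}

Let $F$ be a non-empty subset of a cube $Q_R(z_0)$ and let $0<\eta<R$. For $a>0$ we let
\[
\Omega_a=\{(z,\lambda):\ \dist(z,F)<a\lambda,\ \eta/a<\lambda<aR\},
\]
where the distance is taken with respect to $\|\cdot\|$. We let $K=10^5$. This section is devoted to the following estimate, which is the core of the paper.

\begin{proposition}\label{propS}
Assume that $\av u_2\le1$ on $\Omega_K$. Then
\[
\int_{\Omega_1}|\nabla u|^2\,\lambda\,dz\,d\lambda\lesssim R^{n+2}.
\]
\end{proposition}

\subsection{Localization and Fourier variables}
Let $E=R^{(n+2)/2}$. By \eqref{cacc}, we have $\av u_2+\lambda\av{\nabla u}_2\lesssim1$ on $\Omega_{K/8}$, and $\sigma\lesssim1$ on $\Omega_{20}$. Moreover $\tn{1_{\Omega_K}\beta}\lesssim E$. Each vertical line meets $\Omega_K\setminus\Omega_{1/4}$ in a set of bounded measure with respect to $d\lambda/\lambda$, and hence $\mu(\Omega_K\setminus\Omega_{1/4})\lesssim E^2$. Covering $\Omega_{K/8}\setminus\Omega_1$ by small Whitney boxes contained in this set, we obtain
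\begin{equation}\label{layer}
\tn{1_{\Omega_{K/8}\setminus\Omega_1}(1+|u|+\lambda|\nabla u|)}\lesssim E .
\end{equation}
Mollifying $1_{\Omega_2}$ at a scale comparable to $\lambda$, we obtain $\Psi\in C_0^\infty(\Omega_4)$ with $0\le\Psi\le1$, $\Psi=1$ on $\Omega_1$, and $\lambda^{|\alpha|+2j}|\nabla^\alpha\partial_t^j\Psi|\le c_{\alpha,j}$. We let
\[
w=\Psi u,\qquad J=\Psi A\nabla u,\qquad h=u\,\partial_t\Psi-(A\nabla u)\nabla\Psi .
\]
These are $L^2$ functions with compact support in $\R^{n+2}_+$, and $\partial_tw=\dv J+h$. Furthermore $\av w_2+\lambda\av{\nabla w}_2\lesssim1$ everywhere. Let
\[
\Phi=E+\tn{\lambda\nabla w}+\tn{\lambda J}<\infty .
\]
We have to prove that $\Phi\lesssim E$. By \eqref{layer}, \eqref{fub} and \eqref{ell},
\begin{equation}\label{basic}
\tn{\lambda^2h}\lesssim E,\qquad \tn{1_{\Omega_{20}}\sigma}\lesssim\Phi,\qquad \Phi^2\le c\int\lambda J\cdot\nabla w\,dz\,d\lambda+c'E^2 .
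\end{equation}

We take the unitary Fourier transform in $z$, with dual variable $\zeta=(\xi,\tau)$. Let $\rho=(|\xi|^4+\tau^2)^{1/4}$, $\xi'=\xi/\rho$ and $\tau'=\tau/\rho^2$. In terms of the variable $s=\lambda\rho$ we define
\[
\sw(\zeta,s)=\hat w,\qquad \sg(\zeta,s)=\rho^{-1}\widehat{\nabla w},\qquad \sj(\zeta,s)=\rho^{-1}\hat J,\qquad \sh(\zeta,s)=\rho^{-2}\hat h .
\]
For almost every $\zeta$ these functions have compact support in $0<s<\infty$, and
\begin{equation}\label{ode}
\sg=(i\xi'\sw,\partial_s\sw),\qquad i\tau'\sw=i\xi'\cdot\sj_{||}+\partial_s\sj_\perp+\sh .
\end{equation}
We write $\iint$ for integration with respect to $ds\,d\zeta$. By Plancherel's theorem,
\[
\iint s(|\sg|^2+|\sj|^2)\le\Phi^2,\qquad \iint s^3|\sh|^2\lesssim E^2 .
\]
If we multiply \eqref{ode} by $\omega\bar\sw$, where $\omega(s)$ is real and smooth, and take real parts, then the time derivative drops out and we get
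\begin{equation}\label{energy}
\operatorname{Re}\iint\omega\,\sj\cdot\bar\sg=\operatorname{Re}\iint\bigl(\omega\,\sh\cdot\bar\sw-\omega'\,\sj_\perp\cdot\bar\sw\bigr).
\end{equation}

Given $\fm\in C_0^\infty(\R^{n+1})$, we let $\fm_\lambda$ be the multiplier operator with symbol $\fm(\lambda\circ\zeta)$, acting on the slice at height $\lambda$. We only use symbols which are real functions of $\rho$, and then $\fm_\lambda$ acts as multiplication by $\fm(s)$. The proof of Proposition \ref{propS} is based on three lemmas.

\begin{lemma}\label{lemmul}
If $\fm\in C_0^\infty(\R^{n+1})$, then $\tn{\lambda(\fm_\lambda J-\bar A\,\fm_\lambda\nabla w)}\le c_\fm E$.
\end{lemma}

\begin{lemma}\label{lemlow}
Let $0<\delta\le1$. Then
\begin{enumerate}
\item[$(i)$] $\displaystyle\iint(1+s)|\sw|^2\lesssim\Phi^2$,
\item[$(ii)$] $\displaystyle\iint_{s<\delta}s(|\sg|^2+|\sj|^2)\lesssim\delta\Phi^2+c_\delta E^2$,
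\item[$(iii)$] $\displaystyle\int|\sj_\perp(\zeta,s)|^2\,d\zeta\lesssim\Phi^2+c_\delta E^2$ whenever $\delta^2\le s\le1$.
\end{enumerate}
\end{lemma}

For $0<\delta<1/10$ we let $\varepsilon=1/\log(1/\delta)$ and $\pi(s)=\chi(\log s/\log\delta)$. Then $\pi$ is non-increasing, $\pi=1$ on $(0,\delta^2]$, $\pi=0$ on $[\delta,\infty)$, and $|s\pi'|\lesssim\varepsilon$.

\begin{lemma}\label{lemtr}
Let $T^2=\iint|\pi'|\,|\sw|^2$. Then $T\lesssim\varepsilon^{1/2}\Phi+c_\delta E$.
\end{lemma}

The implicit constants in these lemmas do not depend on $\delta$. We first use the lemmas to prove the proposition.

\subsection{Proof of Proposition \ref{propS}}
Let $\theta(s)=(1-\pi(s))(1-\chi(\delta s))$. Then $\theta=1$ on $[\delta,1/\delta]$, and $\theta$ is supported in $[\delta^2,2/\delta]$. Let $\fm(s)=s^{-1/2}\theta(s)$ and
\[
\mathcal M^2=\iint\theta^2|\sg|^2=\tn{\lambda\fm_\lambda\nabla w}^2 .
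\]
By Lemma \ref{lemmul} and the ellipticity of $\bar A$,
\[
\operatorname{Re}\iint\theta^2\,\sj\cdot\bar\sg=\int\lambda\,\fm_\lambda J\cdot\fm_\lambda\nabla w\,dz\,d\lambda\ge\Gamma^{-1}\mathcal M^2-c_\delta E\mathcal M,
\]
and also $\iint\theta^2|\sj|^2\lesssim\mathcal M^2+c_\delta E^2$. We use \eqref{energy} with $\omega=\theta^2$, for which $|\omega'|\lesssim|\pi'|+\delta1_{\{s\ge1/\delta\}}$. Since $\int|\pi'|\,ds=1$, Lemma \ref{lemlow} $(iii)$ gives
\[
\iint|\pi'|\,|\sj_\perp|\,|\sw|\lesssim T(\Phi+c_\delta E).
\]
By Lemma \ref{lemlow} $(i)$,
\begin{equation}\label{tails}
\iint_{s\ge1/\delta}|\sj|\,|\sw|\lesssim\delta\Phi^2,\qquad \iint_{s\ge\delta^2}(1+s)|\sh|\,|\sw|\le c_\delta E\Phi .
\end{equation}
Using Lemma \ref{lemtr} and $E\le\Phi$ we conclude that $\mathcal M^2\lesssim\varepsilon^{1/2}\Phi^2+c_\delta E\Phi$. Hence, by Young's inequality,
\begin{equation}\label{middle}
\Bigl(\iint_{\delta\le s\le1/\delta}|\sj|^2\Bigr)^{1/2}\lesssim\varepsilon^{1/4}\Phi+c_\delta E .
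\end{equation}

Next we use \eqref{energy} with $\omega(s)=s\chi(s/\delta)$. Then $\omega(s)=s$ for $s\ge2\delta$, and $|\omega'|\lesssim1_{\{s\ge\delta\}}$. Therefore
\begin{align*}
\int\lambda J\cdot\nabla w\,dz\,d\lambda&=\operatorname{Re}\iint s\,\sj\cdot\bar\sg\\
&\lesssim\iint_{s<2\delta}s|\sj|\,|\sg|+\iint_{s\ge\delta}|\sj|\,|\sw|+\iint_{s\ge\delta}s|\sh|\,|\sw| .
\end{align*}
The first term is estimated by Lemma \ref{lemlow} $(ii)$. The part of the second term where $s\le1/\delta$ is estimated by \eqref{middle} and Lemma \ref{lemlow} $(i)$. What remains is covered by \eqref{tails}. In view of \eqref{basic} we arrive at
\[
\Phi^2\le c\,\varepsilon^{1/4}\Phi^2+c_\delta E\Phi,
\]
with $c$ independent of $\delta$. We fix $\delta$ so small that $c\,\varepsilon^{1/4}\le1/2$, and we obtain $\Phi\lesssim E$. This proves the proposition, modulo the three lemmas.\qed

\subsection{Proof of Lemma \ref{lemmul}}
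We have $\fm_\lambda f=k_\lambda*f$ for a Schwartz function $k$. With $\mathcal E=(A-\bar A)\nabla u$ we write
\[
\fm_\lambda J-\bar A\,\fm_\lambda\nabla w=\fm_\lambda(\Psi\mathcal E)-\fm_\lambda\bigl(\bar A(u\otimes\nabla\Psi)\bigr)+[\fm_\lambda,\bar A]\nabla w .
\]
The second term is controlled by \eqref{layer}. For the first we apply a partition of unity at scale $\lambda$ to the product of the kernel and $\Psi$. This gives
\[
|\fm_\lambda(\Psi\mathcal E)(z,\lambda)|\le c_\fm\int(1+\|y\|)^{-n-3}\,(1_{\Omega_5}\mathcal E^\sharp)(z-\lambda\circ y,\lambda)\,dy .
\]
By Minkowski's inequality, \eqref{fub} and Definition \ref{defeff} $(iii)$,
\[
\tn{\lambda\fm_\lambda(\Psi\mathcal E)}\le c_\fm\tn{1_{\Omega_{20}}\beta\sigma}\le c_\fm E .
\]
For the commutator, Minkowski's inequality and a translation give
\[
\tn{\lambda[\fm_\lambda,\bar A]\nabla w}\le\int|k(y)|\ \tn{\bigl(\bar A(z,\lambda)-\bar A(z+\lambda\circ y,\lambda)\bigr)\lambda\nabla w(z,\lambda)}\,dy .
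\]
Let $a=2+2\|y\|$. Recall that $\lambda\av{\nabla w}_2\lesssim1_{\Omega_{10}}$. By \eqref{fub} and \eqref{oscbar}, the norm inside the integral is at most
\[
c\,a^c\,\tn{1_{\Omega_{10}}\av\beta_{5a}}\lesssim a^{c'}E ,
\]
where the last step uses the Carleson condition on a cube of size comparable to $aR$. Since $k$ decays rapidly, the lemma follows.\qed

\subsection{Proof of Lemma \ref{lemlow}}
Fix $\zeta$ and let
\[
e=e(\zeta)=\int_0^\infty\bigl(s|\sg|^2+s|\sj|^2+s^3|\sh|^2\bigr)\,ds,
\]
so that $\int e\,d\zeta\lesssim\Phi^2$. We claim that
\begin{equation}\label{high}
\int_{1/2}^\infty s|\sw|^2\,ds\lesssim e .
\end{equation}
If $|\xi'|\ge1/2$ this is clear, as $|\sw|\le2|\sg|$. Otherwise $|\tau'|\ge1/2$. We then multiply \eqref{ode} by $\omega\bar\sw$, with $\omega=s^3/(1+s^2)$, and integrate by parts to get
\[
\int\omega|\sw|^2\,ds\lesssim\int\bigl(\omega(|\sj|+|\sh|)|\sw|+\omega|\sj|\,|\sg|+|\omega'|\,|\sj|\,|\sw|\bigr)\,ds .
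\]
Since $\omega\le\min\{s,s^3\}$ and $|\omega'|^2\lesssim s\omega$, the Cauchy-Schwarz inequality gives $\int\omega|\sw|^2\,ds\lesssim e$. This proves \eqref{high}.

Let $0<s\le1$. We integrate $\partial_s\sw$ from $s$ to a point of $[1/2,1]$ and average over that point. By \eqref{high},
\begin{equation}\label{ptw}
|\sw(s)|^2\lesssim(1+|\log s|)\,e .
\end{equation}
Together \eqref{high} and \eqref{ptw} prove $(i)$. In the same way, using \eqref{ode} for $\partial_s\sj_\perp$ and the bound $\int_0^1|\sw|\,ds\lesssim e^{1/2}$, we get
\begin{equation}\label{ptj}
|\sj_\perp(s)|\lesssim e^{1/2}+\int_s^1|\sj|\,ds'+\int_s^1|\sh|\,ds' .
\end{equation}

In the proof of $(ii)$ we can assume that $\delta\le1/4$. We have $\int_s^1|\sj|\,ds'\le(|\log s|\,e)^{1/2}$, and by Hardy's inequality
\[
\int_0^1s\Bigl(\int_s^1|\sh|\,ds'\Bigr)^2ds\le\int_0^\infty s^3|\sh|^2\,ds .
\]
Hence \eqref{ptw} and \eqref{ptj} imply that
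\[
\iint_{s<2\delta}s(|\sw|^2+|\sj_\perp|^2)\lesssim\delta\Phi^2+E^2 .
\]
With $\fm=1-\chi(\rho/\delta)$ it follows that
\[
\tn{\lambda\fm_\lambda\nabla_{||}w}+\tn{\lambda\fm_\lambda J_\perp}\lesssim\delta^{1/2}\Phi+E .
\]
The transversal component of Lemma \ref{lemmul} and the invertibility of $\bar A_{\perp\perp}$ give $\tn{\lambda\fm_\lambda\partial_\lambda w}\lesssim\delta^{1/2}\Phi+c_\delta E$. One more application of Lemma \ref{lemmul} gives the same bound for $\tn{\lambda\fm_\lambda J}$. This proves $(ii)$.

To prove $(iii)$ we take the $L^2(d\zeta)$ norm in \eqref{ptj}. The first and the last term contribute at most $c\Phi+c_\delta E$. We split the second term over the intervals $[\kappa/2,\kappa]$, where $\kappa\in[\delta^2,1]$ is dyadic. By the Cauchy-Schwarz inequality and $(ii)$, its norm is at most
\[
c\sum_\kappa\Bigl(\iint_{\kappa/2<s<\kappa}s|\sj|^2\Bigr)^{1/2}\lesssim\sum_\kappa(\kappa^{1/2}\Phi+c_\kappa E)\lesssim\Phi+c_\delta E .
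\]
This proves $(iii)$.\qed

\subsection{Proof of Lemma \ref{lemtr}}
The symbol $\pi(\rho)$ belongs to $C_0^\infty(\R^{n+1})$. Let $v=\pi_\lambda w$. Since $\sw$ has compact support in $s>0$, an integration by parts gives
\begin{align*}
\frac12T^2=\operatorname{Re}\iint\pi\,\partial_s\sw\cdot\bar\sw&=\int\partial_\lambda w\cdot v\,dz\,d\lambda\\
&=\int\partial_\lambda u\cdot\Psi v\,dz\,d\lambda+\int(\partial_\lambda\Psi)\,u\cdot v\,dz\,d\lambda .
\end{align*}
By the fundamental theorem of calculus in $\lambda$,
\[
\fint_{Q_\lambda(z)}|w(\cdot,\lambda)|\lesssim\av w_2+\lambda\av{\nabla w}_2\lesssim1 .
\]
As $\pi_\lambda$ has a Schwartz kernel, it follows that $\nu_v\le c_\delta$. Hence the last integral is at most $c_\delta E^2$ by \eqref{layer}. To the other one we apply Lemma \ref{lemcan} with $V=\Psi v$. We have $\nu_V\le c_\delta$ and $\sD V\lesssim\sD v+c_\delta1_{\Omega_4\setminus\Omega_1}$, and the integrand on the right hand side in Lemma \ref{lemcan} vanishes outside $\Omega_{20}$. By the Cauchy-Schwarz inequality and \eqref{basic},
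\[
T^2\lesssim\Phi\bigl(c_\delta E+\tn{\sD v}\bigr).
\]
Since $s\le\delta$ on the support of $\pi$, Plancherel's theorem and Lemma \ref{lemlow} $(i)$, $(ii)$ give
\[
\tn{\sD v}^2\lesssim\iint\bigl(s\pi^2|\sg|^2+s|\pi'|^2|\sw|^2+s^3\pi^2|\sw|^2\bigr)\lesssim\delta\Phi^2+c_\delta E^2+\varepsilon T^2 .
\]
Thus $T^2\lesssim\Phi(\delta^{1/2}\Phi+\varepsilon^{1/2}T+c_\delta E)$. Since $\delta^{1/2}\lesssim\varepsilon$, Young's inequality completes the proof.\qed

\section{Estimates of maximal functions}\label{sec6}

Fix $0\le P\in C_0^\infty(Q_1(0))$ with integral one, and let
\[
U(z,r)=\int_0^\infty(P_\lambda*u)(z)\,\partial_\lambda\bigl(\chi(\lambda/r)\bigr)\,d\lambda .
\]
This is a weighted average of $u$ over $W_2(z,r)$, and it is continuous in $(z,r)$. By \eqref{cacc},
\begin{equation}\label{Uosc}
\av{u-U(z,r)}_a(z,r)\lesssim r\av{\nabla u}_{2a}(z,r).
\end{equation}

\begin{proposition}\label{propN}
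Let $F\subset\R^{n+1}$ be compact, let $R>0$, and let
\[
\Omega=\{(z,\lambda):\ \dist(z,F)<4\lambda,\ \lambda<4R\}.
\]
Then
\[
\int_F\,\sup_{0<r<R}|U(z,r)-U(z,R)|^2\,dz\lesssim\int_\Omega\sigma^2\,d\mu .
\]
\end{proposition}

\begin{proof}
By monotone convergence, linearization and duality, it suffices to prove that
\[
I:=\int f(z)\cdot\bigl(U(z,R)-U(z,r(z))\bigr)\,dz\quad\text{satisfies}\quad|I|\lesssim\|f\|_2\,\tn{1_\Omega\sigma},
\]
whenever $f$ is bounded and supported in $F$, and $r(z)\le R$ is measurable and bounded away from zero. Let
\[
f_\lambda(z)=f(z)\bigl(\chi(\lambda/r(z))-\chi(\lambda/R)\bigr),\qquad g_\lambda=\lambda\partial_\lambda f_\lambda .
\]
Then $\int_0^\infty|g_\lambda|\,d\lambda/\lambda\le2|f|$ and $\tn{g_\lambda}\lesssim\|f\|_2$. An integration by parts gives $I=\int\partial_\lambda(P_\lambda*u)\cdot f_\lambda\,dz\,d\lambda$. Furthermore,
\[
\partial_\lambda(P_\lambda*u)=P_\lambda*\partial_\lambda u-\sum_{j=1}^n(x_jP)_\lambda*\partial_ju-2\lambda\,(tP)_\lambda*\partial_tu .
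\]
Hence $I$ is a sum of integrals of the types estimated in Lemma \ref{lemcan}, with test functions $V=k_\lambda*f_\lambda$, $k\in C_0^\infty(Q_1(0))$. For these, the integrand on the right hand side in Lemma \ref{lemcan} vanishes outside $\Omega$. Since $\av{\nu_V}_2\lesssim\fint_{Q_{6\lambda}(z)}|f|$, Carleson's embedding theorem gives $\tn{\beta\av{\nu_V}_2}\lesssim\|f\|_2$. It remains to show that $\tn{\sD V}\lesssim\|f\|_2$.

The function $\sD V$ is bounded by a finite sum of terms $|k'_\lambda*g_\lambda|$ and $|q_\lambda*f_\lambda|$, where $k',q\in C_0^\infty(\R^{n+1})$ and $\int q=0$. The first terms are controlled by $\tn{g_\lambda}$. For the others let $G=\int_0^\infty P_s*g_s\,ds/s$. By duality and the maximal theorem, $\|G\|_2\lesssim\|f\|_2$, and hence $\tn{q_\lambda*G}\lesssim\|f\|_2$. Since $f_\lambda=\int_0^\lambda g_s\,ds/s$,
\[
q_\lambda*(f_\lambda-G)=\int_0^\lambda q_\lambda*(g_s-P_s*g_s)\,\frac{ds}s-\int_\lambda^\infty q_\lambda*P_s*g_s\,\frac{ds}s .
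\]
By Plancherel's theorem, the operators acting on $g_s$ in this display have norm at most $c\min\{s/\lambda,\lambda/s\}$ on $L^2$. Schur's test gives $\tn{q_\lambda*(f_\lambda-G)}\lesssim\tn{g_\lambda}$, and the proof is complete.
\end{proof}

\section{Proof of the main results}\label{sec7}

By Theorem \ref{theff}, Propositions \ref{propS} and \ref{propN} apply under the assumptions of Theorem \ref{thA}. In this section $a$ is a fixed large aperture. We use that an open set $O$ of finite measure is a union, with bounded overlap, of cubes $Q=Q_R(z_0)\subset O$, for each of which there is a point $z'\notin O$ with $\|z'-z_0\|\lesssim R$.

\subsection{Proof of Theorem \ref{thA}}
Assume that $\tilde N_*u\in L^p$. For $0<\eta<1$ let
\[
\tilde S(z)^2=\int_\eta^{1/\eta}\int\Bigl(1-\frac{\|y-z\|}\lambda\Bigr)_+|\nabla u(y,\lambda)|^2\,\frac{dy\,d\lambda}{\lambda^{n+1}} .
\]
This function is continuous, and $\tilde S\le c_\eta N_a\in L^p$ by \eqref{cacc}. Let $\alpha>0$ and $0<\gamma<1$. Let $Q$ be one of the cubes associated to $O=\{\tilde S>\alpha\}$, and let $F=Q\cap\{N_a\le\gamma\alpha\}$. We can assume that $F\neq\emptyset$.

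For $z\in F$ and $\lambda>R$, the weights defining $\tilde S(z)$ and $\tilde S(z')$ differ by at most $cR/\lambda$. By \eqref{cacc}, the part of $\tilde S(z)^2$ with $\lambda>R$ is therefore at most $\alpha^2+c(\gamma\alpha)^2$. If $R>\eta$, then $\av u_2\lesssim\gamma\alpha$ on the region $\Omega_K$ built on $F$. By Proposition \ref{propS}, the part with $\lambda<R$ has integral over $F$ at most $c(\gamma\alpha)^2|Q|$. If $R\le\eta$ this part vanishes. For small $\gamma$, Chebyshev's inequality and summation over the cubes give
\[
|\{\tilde S>2\alpha,\ N_a\le\gamma\alpha\}|\lesssim\gamma^2|\{\tilde S>\alpha\}| .
\]
We fix $\gamma$ small depending on $p$ and integrate in $\alpha$ to get $\|\tilde S\|_p\lesssim\|N_a\|_p$. Letting $\eta\to0$ and changing apertures, we obtain the first inequality.

Assume now that $Su\in L^p$, and let
\[
u^*(z)=\sup_{\eta\le r\le1/\eta}|U(z,r)-U(z,1/\eta)| .
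\]
This function is continuous, and $u^*\le c_\eta S_a\in L^p$ by \eqref{Uosc}. Let $Q$ be one of the cubes associated to $O=\{u^*>\alpha\}$, let $R'=\min\{R,1/\eta\}$, and let $F$ be a compact subset of $Q\cap\{S_a\le\gamma\alpha\}$. For $z\in F$ and $r\ge R$, \eqref{Uosc} shows that $|U(z,r)-U(z',r)|\lesssim\gamma\alpha$. Hence
\[
u^*(z)\le\alpha+c\gamma\alpha+\sup_{0<r<R'}|U(z,r)-U(z,R')|,\qquad z\in F .
\]
We apply Proposition \ref{propN} with $R'$ in place of $R$. Given $y$, let $z\in F$ be a point closest to $y$. If $(y,\lambda)\in\Omega$, then $\sigma(y,\lambda)\lesssim\lambda\av{\nabla u}_a(z,\lambda)$. Thus the integral of $\sigma^2\,d\lambda/\lambda$ over each vertical line in $\Omega$ is at most $c(\gamma\alpha)^2$, and $\int_\Omega\sigma^2\,d\mu\lesssim(\gamma\alpha)^2|Q|$. As before, we obtain
\[
|\{u^*>2\alpha,\ S_a\le\gamma\alpha\}|\lesssim\gamma^2|\{u^*>\alpha\}|
\]
and $\|u^*\|_p\lesssim\|S_a\|_p$, uniformly in $\eta$.

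Since $S_{4a}\in L^p$, we have $\lambda\av{\nabla u}_a\le c_u\lambda^{-(n+2)/p}$. By \eqref{Uosc}, $U(z,r)$ converges as $r\to\infty$ to a constant $u_\infty$ which is independent of $z$. Fatou's lemma gives $\|\sup_r|U(\cdot,r)-u_\infty|\|_p\lesssim\|Su\|_p$. One more application of \eqref{Uosc} proves the second inequality.\qed

\subsection{Proof of Theorem \ref{thB}}
It is clear that $(iii)$ implies $(i)$. Let $F_0$ be a bounded measurable set. By the Lebesgue density theorem and Egorov's theorem, $F_0$ is, up to a null set, a countable union of compact sets $F$ with the following property. There is $R<(20K)^{-1}$ such that $F$ is contained in a cube $Q_R(z_0)$, and
\begin{equation}\label{dens}
|F_0\cap Q_{\lambda/4}(y)|\ge\tfrac12|Q_{\lambda/4}(y)|\quad\text{if }\dist(y,F)<10K\lambda,\ \lambda<10KR .
\end{equation}

Suppose that $\tilde N_*^1u\le k$ on $F_0$. By \eqref{dens}, each region $W_2(y,\lambda)$ with $(y,\lambda)\in\Omega_K$ is covered by a bounded number of regions $W_2(z,\lambda')$ with $z\in F_0$, $\lambda'\approx\lambda$ and $\lambda'<1$. Hence $\av u_2\lesssim k$ on $\Omega_K$, uniformly in $\eta$. Proposition \ref{propS} shows that $S^Ru\in L^2(F)$. Thus $(i)$ implies $(ii)$ almost everywhere.

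Suppose that $S^1u\le k$ on $F_0$. By \eqref{dens} and Fubini's theorem, $\lambda|\nabla u|^2$ is integrable with respect to $dz\,d\lambda$ over the region described in \eqref{dens}. Hence $\int_\Omega\sigma^2\,d\mu<\infty$, with $\Omega$ as in Proposition \ref{propN}. This has two consequences for almost every $z\in F$. First, $\int_0^R\sigma(z,\lambda)^2\,d\lambda/\lambda<\infty$, and therefore $\lambda\av{\nabla u}_4(z,\lambda)\to0$ as $\lambda\to0$. Second, $U(z,r)$ converges as $r\to0$. Indeed, if Proposition \ref{propN} is applied with heights $R'\to0$, then its right hand side tends to zero, while the oscillation of $U(z,\cdot)$ over $(0,R')$ is monotone in $R'$. By \eqref{Uosc}, $u$ has a non-tangential limit at $z$. Thus $(ii)$ implies $(iii)$ almost everywhere.\qed

\subsection{Proof of Corollary \ref{corC} and Corollary \ref{corD}}
Corollary \ref{corC} follows from Theorem \ref{thB} and from Proposition \ref{propS}, applied with $F=Q_R(z)$ and $\eta\to0$.

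Assume that $\tilde N_*u\in L^2$. The square function bound in Corollary \ref{corD} is Theorem \ref{thA} with $p=2$. By Theorem \ref{thB}, $u$ has a non-tangential limit $f(z)$ almost everywhere, and $|f|\le\tilde N_*u$. The fundamental theorem of calculus gives
\[
\|u(\cdot,\lambda)-f\|_2^2\lesssim\fint_\lambda^{2\lambda}\|u(\cdot,s)-f\|_2^2\,ds+\int_\lambda^{2\lambda}\|\nabla u(\cdot,s)\|_2^2\,s\,ds .
\]
The second term is at most $c\|\tilde N_*u\|_2^2$, and it tends to zero with $\lambda$. The first is bounded by a constant times
\[
\int\av{u-f(z)}_2(z,\lambda)^2\,dz+\sup_{\|y\|\le2\lambda}\|f(\cdot+y)-f\|_2^2 .
\]
This is also at most $c\|\tilde N_*u\|_2^2$, and it tends to zero by dominated convergence. The corollary follows.\qed

\begin{remark}\label{remell2}
A solution to an elliptic system is a solution to \eqref{eq} which, like $A$, does not depend on $t$. The elliptic versions of Theorem \ref{thB} and Corollary \ref{corC} are therefore special cases of the parabolic ones. If Propositions \ref{propS} and \ref{propN} are applied to products of a subset of $\R^n$ with a time interval, they give the corresponding estimates on $\R^n$. With these, the proofs of Theorem \ref{thA} and Corollary \ref{corD} apply without change, using cubes in $\R^n$.
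\end{remark}

\end{document}
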